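\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\XX}{\mathbb X}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\bP}{\mathbf P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sO}{\mathsf O}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}

\title{Uncertainty for cusp excursions and escape of mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a finite volume locally symmetric space of rank one, every square
integrable eigenfunction of the Laplacian has a definite fraction of its mass in a fixed
compact set. The fraction depends only on the universal cover, and no Hecke operators are
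used. As in the approach of Dyatlov--Zworski~\cite{DZ} to spectral gaps, we work with
an invariant distribution on the boundary and reduce the problem to an uncertainty
principle, here for sets defined by cusp excursions.
\end{abstract}

\maketitle

\addtocounter{section}{1}

This note applies an \emph{uncertainty principle} to the problem of \emph{escape of mass}
for eigenfunctions on noncompact quotients. The link between the two is the boundary value
of an eigenfunction, a distribution which is invariant under the lattice.

We begin with the spectral problem. Let $\XX$ be a symmetric space of noncompact type and
rank one, that is, a real, complex or quaternionic hyperbolic space or the Cayley plane.
Let $M=\Gamma\backslash\XX$ be a noncompact quotient of finite volume, and let
$u_j\in L^2(M)$ be normalized eigenfunctions of the Laplacian with eigenvalues tending to
infinity. Quantum unique ergodicity~\cite{RS} predicts that $|u_j|^2\,d\mathrm{vol}$ tends
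to the normalized volume. Since $M$ is not compact, a more basic question comes first:
can these measures tend to zero, with all of the mass disappearing into the cusps?

On the side of harmonic analysis, an uncertainty principle for sets $X,Y\subset\R^m$ says
that $\|\one_Y\cF\one_X\|_{L^2\to L^2}$ is small, where $\cF$ is the Fourier transform.
Bourgain--Dyatlov~\cite{BD} proved this for regular fractal subsets of $\R$.
Dyatlov--Zworski~\cite{DZ} deduced spectral gaps from it in a direct way. They describe an
invariant object on the boundary in two pictures related by the intertwining operator, use
equivariance in place of long time propagation of observables, and compare the two pictures
by the uncertainty principle. Our answer to the question above also compares two boundary pictures by an uncertainty principle.

\medskip
\noindent\textbf{Theorem.}
\emph{For each rank one symmetric space $\XX$ of noncompact type there is $c_\XX>0$ with
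the following property. Every finite volume quotient $M=\Gamma\backslash\XX$ contains a
compact set $\mathcal K$ such that
$$
\int_{\mathcal K}|u|^2\,d\mathrm{vol}\ \geq\ c_\XX\int_M|u|^2\,d\mathrm{vol}
$$
for all eigenfunctions $u\in L^2(M)$ of the Laplacian. In particular, every weak-$*$ limit
of the measures $|u_j|^2\,d\mathrm{vol}$ has mass at least $c_\XX$.}

\medskip
\noindent\textbf{Remark.}
The constant does not depend on $\Gamma$, but it is very small. We do not prove that the
limit has mass $1$.

\medskip
For Hecke eigenfunctions no mass escapes at all on the modular surface, by
Soundararajan~\cite{So}, and on certain arithmetic hyperbolic $4$-manifolds, by
de~Faveri--Shem-Tov~\cite{FS}. Those proofs depend on the Hecke operators. The closest
earlier work is the recent preprint of Cohen--Li--Tao~\cite{CLT} on finite area hyperbolic
surfaces, which draws on the nonlinear uncertainty principle of Cohen--Dyatlov~\cite{CD}.
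We claim no priority for surfaces, and we do not use either paper. To our knowledge the
theorem is new whenever $\dim\XX\geq3$.

Entropy bounds fall short of the theorem. In constant curvature, the method of
Anantharaman--Nonnenmacher~\cite{AN} yields half of the maximal entropy, and this is the
threshold for escape into a cusp, see Einsiedler--Kadyrov--Pohl~\cite{EKP}. Uncertainty
principles for fractal sets were first applied to semiclassical measures by
Dyatlov--Jin~\cite{DJ}. The idea of using them only in the fastest expanding directions is
due to Dyatlov--J\'ez\'equel~\cite{DJe} and Athreya--Dyatlov--Miller~\cite{ADM}. Our wave
packets are a quantitative form of the microlocal lifts of
Silberman--Venkatesh~\cite{SV} and Nelson--Venkatesh~\cite{NV}.

\medskip
\noindent\textbf{Outline of the proof.}
Suppose that $M$ is a surface and $u$ has frequency $\lambda$, and put $T=\log\lambda$.
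Near each geodesic, the boundary value of $u$ gives a function $f$ on $\R$. The density
$|f(p)|^2$ describes the geodesic flow around time $T/2$, and $|\hat f(q)|^2$ describes it
around time $-T/2$. Here $\cF$ is the local form of the intertwining operator. By
equivariance, the two descriptions have the same statistics.

Assume that almost all of the mass lies high in the cusps. A typical trajectory then
consists of ascents, each followed by a descent of the same length. An ascent of length
$\ell$ localizes $p$ by a factor $e^{-\ell}$, and a descent does the same to $q$. The
elementary uncertainty principle shows that a descent at time $t$ forces a descent at time
$t+T$. This is not yet a contradiction, since the excursions might repeat with period $T$.

To gain more, we look at the time $k=\eps\ell$ after the end of a descent of length $\ell$.
There $f$ behaves like a sum of about $e^k$ plane waves on intervals of length $e^\ell$.
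The matching descent, $T$ units of time later, is seen on a long horocycle which winds
around a cusp at a \emph{varying} speed. Functions on this horocycle do not correlate with
plane waves. Hence $|f|^2$ acts like Lebesgue measure, which gives exponentially small
weight to a new ascent. The exceptions are that the later descent ends later, or is longer
by a definite factor. Let $F(\eps)$ be the probability that for some large $\ell$ the
trajectory descends during $(-\ell,-\eps\ell)$. We obtain $F(\eps)\leq F(0.95\eps)$ up to
an error controlled by the mass in compact sets. Since $F$ has to increase by a definite
amount, this mass is bounded below.

\medskip
\noindent\textbf{Notation.}
The Fourier transform $\cF f=\hat f$ is unitary, and $X(\delta)$ is the
$\delta$-neighbourhood of $X$. Constants $C$ may depend on $\Gamma$ and on parameters which
have been fixed, unless we say otherwise. The symbol $o(1)$ refers to $h=1/\lambda\to0$.

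\section{Ingredients}

\subsection{Rank one groups and cusps}
We scale the metric so that the minimum of the sectional curvature is $-1$. Let $G$ be the
identity component of the isometry group and $K$ the stabilizer of $o\in\XX$. Let $a_t$ be
the translations along a unit speed geodesic through $o$, and $M_0$ their centralizer in
$K$. Then
$$
\mathfrak g=\bar\fz\oplus\bar\fv\oplus\mathfrak g_0\oplus\fv\oplus\fz,
$$
where $\Ad(a_{-t})$ acts on the summands by $e^{-t},e^{-t/2},1,e^{t/2},e^t$. For real
hyperbolic spaces $\fv=0$. Put $m=\dim\fz$, $d=\dim\XX-1$, $N=\exp(\fv\oplus\fz)$ and
$\bar N=\exp(\bar\fv\oplus\bar\fz)$. We identify $\fz$ and $\bar\fz$ with $\R^m$, using
$M_0$-invariant norms, and denote their exponentials by $z_p$ and $\bar z_q$. Thus
$$
z_pa_t=a_tz_{e^tp},\qquad \bar z_qa_t=a_t\bar z_{e^{-t}q}.
$$

It suffices to prove the theorem on a finite cover. We may therefore assume that
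$\Gamma\subset G$ is neat~\cite[Chapter~VI]{Ra}. There are finitely many classes of cusp
points $\xi$, and the stabilizer of each is a lattice in a conjugate of $N$, see~\cite{GR}.
Put $\cX=\Gamma\backslash G$. Distances on $\cX$ come from a left invariant metric on $G$,
and derivatives are taken along left invariant vector fields.

Let $H_\xi$ be minus the Busemann function at $\xi$. We normalize these functions
equivariantly, so that the horoballs $\{H_\xi>0\}$ are at distance at least $10$ from each
other. The \emph{height} $H(g)=\max(0,\sup_\xi H_\xi(go))$ is a proper function on $\cX$.
Its derivative along the flow $g\mapsto ga_t$ is denoted by $H'$.

The formula for the Poisson kernel~\cite[Chapter~IX, Theorem~3.8]{He} gives the following.
If $\x$ is not the backward endpoint of $ga_to$, then for some $D>0$, $c\geq0$ and
$p_0\in\R^m$,
\begin{equation}\label{e:height}
e^{-H_\xi(gz_pa_to)}=D^{-1}\big(e^{-t}+2c+e^t\varrho(p)^2\big),\qquad
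\varrho(p)^2=c^2+|p-p_0|^2 .
\end{equation}
In the remaining case $H_\xi(gz_pa_to)+t$ is constant. The same holds for $\bar z_q$ with
time reversed.

An \emph{excursion} is a maximal time interval on which $H>0$. By~\eqref{e:height}, a finite
excursion is symmetric about its \emph{top} $t^*=-\log\varrho(p)$. The part after the top
is the \emph{descent}. Put
$$
\sA=\{H>0,\ H'>0\},\qquad \sB=\{H>0,\ H'<0\}.
$$
Let $\sA_L$ be the set of $g$ with $ga_t\in\sA$ for $|t|<L$, define $\sB_L$ similarly, and
put $\sO_L=\cX\setminus(\sA_L\cup\sB_L)$. We record four consequences
of~\eqref{e:height}. In them $\delta>0$ is small and depends only on $\XX$.

\begin{itemize}
\item[(E1)] On an excursion $H$ is concave and $\tanh(|t-t^*|/2)\leq|H'|\leq1$. Hence $H$
differs by at most $2$ from the time to the nearer end of the excursion.
\item[(E2)] If $H(ga_e)=0$ and $t>e$, then the trajectory spends at least half of $[e,t]$
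outside $\sB$.
\item[(E3)] The $\delta$-neighbourhoods of $\sA_1$ and $\sB_1$ lie in $\sA$ and $\sB$
respectively.
\item[(E4)] Suppose that the points $gz_pa_to$, $p\in E$, lie in one horoball, and that the
trajectories of $gz_p$ stay in $\sA$ during $(t,t+L)$. Then
$\operatorname{diam}E\leq2e^{-t-L}$. Similarly, suppose that the points
$g\bar z_qa_{-k}o$, $q\in E$, lie in one horoball, and that the trajectories of $g\bar z_q$
stay in $\sB$ during $(-\ell,-k)$. Then $\operatorname{diam}E\leq Ce^{-\ell}$.
\end{itemize}
In (E4) only one horoball can occur if $E$ lies in a cube of side $\delta e^{-t}$,
respectively $\delta e^{-k}$.

\subsection{Estimates on horocycles}
Long ascents are rare for Lebesgue measure. The next lemma is a simple estimate of the kind
used in~\cite{KKLM}.

\begin{lemm}\label{l:ascent}
For $L$ large enough, all $g\in\cX$ and all $j\geq0$,
$$
\int_{[0,1]^m}\exp\Big(\frac12\int_0^j\one_{\sA_L}(gz_pa_t)\,dt\Big)\,dp\leq Ce^{j/L}.
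$$
\end{lemm}

\begin{proof}
Fix $t_0\in[0,L)$, put $t_i=t_0+iL$, and let $E_i=\{p: gz_pa_{t_i}\in\sA_L\}$. By Jensen's
inequality in $t_0$, it suffices to bound the integral of
$\prod_{t_i\leq j}(1+e^{L/2}\one_{E_i})$.

By (E4), the part of $E_i$ in a cube of side $\delta e^{-t_i}$ is covered by a bounded
number of cubes of side $\delta e^{-t_i-L}$. By induction, the intersection of $[0,1]^m$
with any $n$ of the sets $E_i$ has measure at most $C(C_0e^{-L})^n$, where $C_0$ depends
only on $\XX$. Expanding the product gives the bound $C(1+C_0e^{-L/2})^{j/L+1}$.
\end{proof}

The next lemma is the source of the gain over the elementary uncertainty principle. It is
an analogue, inside a cusp, of the bounds on twisted horocycle averages in~\cite{Ve}. The
lower bound on $R$ is essential, because short pieces of the horocycle are nearly periodic.

\begin{lemm}\label{l:chirp}
Fix $\chi\in C_c^\infty(\R^m)$. Let $g\in\sB$ lie on an excursion with top at time
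$-\log\varrho$, and let $\varrho^{0.85}\leq R\leq\varrho^{0.99}$. Then for all
$\Psi\in C^\infty(\cX)$ and all $\zeta\in\R^m$ with $|\zeta|\geq1$,
$$
\Big|\int\chi(r/R)\Psi(gz_r)e^{-i\zeta\cdot r}\,dr\Big|
\leq CR^m\varrho^{-1/20}\|\Psi\|_{C^{m+3}}.
$$
\end{lemm}

\begin{proof}
We may assume that $\varrho$ is large and $\|\Psi\|_{C^{m+3}}=1$. After conjugating
$\Gamma$, the cusp $\xi$ is the fixed point of $N$ and $H_\xi(na_to)=-t$ for $n\in N$. In
the notation of~\eqref{e:height}, we have $\varrho/2\leq\varrho(r)\leq2\varrho$ on the
support of the integrand.

Write $gz_r=n\,l\,\bar n$ with $n\in N$, $l\in M_0\{a_t\}$ and $\bar n\in\bar N$, all
depending on $r$. The geodesic $\bar na_to$ has its top at time $-\log\varrho(r)$. By the
time reversed form of~\eqref{e:height}, the components of $\log\bar n$ in $\bar\fv$ and
$\bar\fz$ are $O(\varrho^{-1/2})$ and $O(\varrho^{-1})$ respectively.

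The map $\Theta(r)=\Ad(l)|_\fz$ is a similarity. Letting $t\to\infty$ in~\eqref{e:height}
shows that its ratio is
\begin{equation}\label{e:ratio}
\|\Theta(r)\|=D/\varrho(r)^2\geq1/4 .
\end{equation}
For a unit vector $p\in\fz$, the element $l^{-1}\partial_pl$ is the
$\mathfrak g_0$-component of $\Ad(\bar n)p$, which is $O(\varrho^{-1})$. Hence
$\|\nabla\Theta\|\leq C\|\Theta\|/\varrho$. Since $\fz$ is central in the Lie algebra of
$N$, we also have
\begin{equation}\label{e:leftright}
z_{s\Theta p}\,gz_r=gz_r\exp\big(s\Ad(\bar n^{-1})p\big),\qquad
\Ad(\bar n^{-1})p=p+O(\varrho^{-1/2}).
\end{equation}

The group $\Gamma\cap\exp\fz$ is a lattice in $\exp\fz$. Expand the lift of $\Psi$ to $G$
in a Fourier series $\sum_\nu\Psi_\nu$, with $\Psi_\nu(z_pg')=e^{i\nu\cdot p}\Psi_\nu(g')$.
By~\eqref{e:leftright}, the function $\Psi_\nu$ and its first derivatives are bounded at
the points $gz_r$ by $Cb_\nu^{-m-2}$, where $b_\nu=1+\|\Theta(0)\|\,|\nu|$. Put
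$$
U(r)=\Psi_\nu(gz_r)e^{-i\zeta\cdot r},\qquad \Omega(r)=\Theta(r)^{\mathsf T}\nu-\zeta .
$$
Then~\eqref{e:leftright} also gives
\begin{equation}\label{e:ode}
\nabla U=i\Omega U+O(\varrho^{-1/2}b_\nu^{-m-2}),\qquad |\nabla\Omega|\leq Cb_\nu/\varrho .
\end{equation}

Let $\theta=\varrho^{-0.4}$. Since $|\zeta|\geq1$, formula~\eqref{e:ratio} shows that on
the set $\{|\Omega|\leq2\theta\}$ the quantity $|r-p_0|^2$ lies in an interval of length
$C\theta\varrho^2$. This set thus lies in a spherical shell of thickness
$C\theta^{1/2}\varrho$. Its part in the support of the integrand has measure at most
$C\theta^{1/2}\varrho R^{m-1}\leq CR^m\varrho^{-1/20}$.

For the rest of the integral, take a smooth $\chi_0$ which vanishes on the unit ball and
equals $1$ outside the ball of radius $2$. Put
$V=\chi_0(\Omega/\theta)\,\Omega/|\Omega|^2$, so that $|V|\leq C/\theta$ and
$|\nabla V|\leq Cb_\nu/(\varrho\theta^2)$. Multiplying~\eqref{e:ode} by $\chi(r/R)V$ and
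integrating by parts, we find
$$
\Big|\int\chi(r/R)\chi_0(\Omega/\theta)U\,dr\Big|
\leq CR^mb_\nu^{-m-1}\Big(\frac1{R\theta}+\frac1{\varrho\theta^2}
+\frac1{\varrho^{1/2}\theta}\Big)\leq CR^mb_\nu^{-m-1}\varrho^{-1/10}.
$$
Finally, $\sum_\nu b_\nu^{-m-1}\leq C$ by~\eqref{e:ratio}.
\end{proof}

\subsection{Boundary values and wave packets}
Let $\|u\|_{L^2(M)}=1$ and $-\Delta u=(\rho^2+\lambda^2)u$, where
$2\rho=m+\frac12\dim\fv$ and $\lambda>0$ is large. Put
$$
h=1/\lambda,\qquad T=\log\lambda .
$$
Identify the boundary of $\XX$, minus the fixed point of $N$, with $N$, and use coordinates
$x=\exp(w+r)$, $w\in\fv$, $r\in\fz$. The spherical principal series acts on $L^2(N)$ by
$$
\pi(g)v(x)=\kappa(g^{-1},x)^{\rho+i\lambda}\,v(g^{-1}x),
$$
where $\kappa^{2\rho}$ is the Jacobian. It is unitary and irreducible~\cite{Ko}, and it is
equivalent to the representation generated by $u$. Thus there is an isometry
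$$
\iota:L^2(N)\to L^2(\cX),\qquad \iota(\pi(g')v)(g)=\iota v(gg'),\qquad \iota v_K=u,
$$
where $v_K$ is a $K$-fixed unit vector. For smooth vectors, $\iota v(g)$ is the pairing of
$\pi(g)v$ with a $\Gamma$-invariant distribution, the boundary value of $u$. As $\lambda$
is real, the constant terms of $u$ vanish. Hence every $\iota v$ is cuspidal.

We will use the form of the generators. For $Y\in\fv\oplus\fz$, the operator $-d\pi(Y)$ is
the corresponding right invariant vector field on $N$. With a suitable identification of
$\bar\fv,\bar\fz$ with the duals of $\fv,\fz$,
\begin{equation}\label{e:generators}
-d\pi(Y)=\begin{cases}
(\rho+i\lambda)\,Y\cdot w+V_Y,& Y\in\bar\fv,\\
(\rho+i\lambda)\,Y\cdot r+V_Y,& Y\in\bar\fz .
\end{cases}
\end{equation}
Here $V_Y$ is a polynomial vector field independent of $\lambda$. If $w$ has weight $1$ and
$r$ has weight $2$, then $V_Y$ raises weights by $1$ in the first case and by $2$ in the
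second. To check~\eqref{e:generators}, note that the zeroth order coefficient is a multiple
of the Killing pairing of $\Ad(x^{-1})Y$ with the generator of $a_t$. For $Y\in\bar\fz$ the
term $[w,[w,Y]]$ does not contribute, by invariance of the pairing and since $[w,w]=0$.

Put $\mu_v=|\iota v|^2\,dg$. For $\varphi\in\mathcal S(\R^d)$ and
$\sigma=(\sigma_1,\sigma_2)\in[h,1]^2$, let $\varphi_\sigma$ be the positive multiple of
$\varphi(w/\sigma_1,r/\sigma_2)$ with the same $L^2$ norm as $\varphi$. Since $\pi(a_t)$ is
a dilation up to a constant phase, equivariance gives the exact identity
\begin{equation}\label{e:equiv}
\int\phi(ga_t)\,d\mu_{\varphi_\sigma}(g)=\int\phi\,d\mu_{\varphi_{\sigma'}},\qquad
\sigma'=(e^{t/2}\sigma_1,e^t\sigma_2).
\end{equation}

Put $\beta=\sigma_1^2/\sigma_2$. We say that $\sigma$ \emph{resolves} a Lipschitz function
$\phi:\cX\to[-3,3]$ if
\begin{equation}\label{e:resolve}
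\sigma_1\|\nabla_\fv\phi\|_\infty+\sigma_2\|\nabla_\fz\phi\|_\infty
+\frac h{\sigma_1}\|\nabla_{\bar\fv}\phi\|_\infty
+\frac h{\sigma_2}\|\nabla_{\bar\fz}\phi\|_\infty+\beta+\frac h\beta\leq h^{1/200}.
\end{equation}
When $\fv=0$, the parameter $\sigma_1$ only serves to keep the notation uniform. Let
$\gamma$ be the standard Gaussian of norm $1$, and put
$$
\mu=\mu_{\gamma_{\sigma^0}},\qquad \sigma^0=(\sqrt h,\sqrt h).
$$
The next two lemmas are proved in the Appendix.

\begin{lemm}\label{l:packet}
Fix $\varphi,\tilde\varphi\in\mathcal S(\R^d)$ of norm $1$. If $\sigma$ and $\tilde\sigma$
both resolve $\phi$, then
$\int\phi\,d\mu_{\varphi_\sigma}=\int\phi\,d\mu_{\tilde\varphi_{\tilde\sigma}}+o(1)$,
uniformly in $\phi,\sigma,\tilde\sigma$.
\end{lemm}

\begin{lemm}\label{l:mass}
There is $C_\XX$, depending only on $\XX$, such that for each compact
$\mathcal K\subset\cX$ there is a compact $\mathcal K'\subset M$ with
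$\mu(\mathcal K)\leq C_\XX\|u\|_{L^2(\mathcal K')}^2+o(1)$.
\end{lemm}

By Lemma~\ref{l:packet} and~\eqref{e:equiv}, if $\phi$ is bounded and Lipschitz uniformly
in $h$, then
\begin{equation}\label{e:stationary}
\int\phi(ga_t)\,d\mu(g)=\int\phi\,d\mu+o(1)\quad\text{uniformly for }|t|\leq0.4T .
\end{equation}

\subsection{The Fourier transform along horocycles}
We now describe the boundary value in two ways, which are related by the Fourier transform.
Put
$$
R_1=h^{-0.46},\qquad R_2=h^{-0.01},\qquad g_\pm=ga_{\pm T/2}.
$$

\begin{lemm}\label{l:model}
There are functions $f_g\in L^2(\R^m)$, $g\in\cX$, supported in $\{|p|\leq R_1\}$, such
that $\int_\cX\|f_g\|^2\,dg=1$ and the measures
$$
\bP_+(E)=\int_\cX\int\one_E(g_+z_p)|f_g(p)|^2\,dp\,dg,\qquad
\bP_-(E)=\int_\cX\int_{|q|\leq R_2}\one_E(g_-\bar z_q)|\hat f_g(q)|^2\,dq\,dg
$$
satisfy $\bP_\pm=\mu_{\varphi^\pm_{\sigma^\pm}}+o(1)$ in total variation. Here
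$\varphi^\pm$ are fixed Schwartz functions of norm $1$, and
$\sigma^+=(h^{1/4},R_2^{-1})$, $\sigma^-=(h^{3/4},hR_1)$.
\end{lemm}

\begin{proof}
For $\psi\in\mathcal S(\R^m)$ put
$[\psi](w,r)=h^{-d/4}\gamma(w/\sqrt h)\psi(r/\sqrt h)$, where now $\gamma$ is the Gaussian
on $\fv$. The map $\psi\mapsto\iota[\psi]$ is an isometry, and
$\pi(z_{\sqrt hp})[\psi]=[\psi(\cdot-p)]$. Take a real even $\chi\in C_c^\infty$ of norm
$1$, supported in the unit ball. Define
$$
\psi^-=R_1^{-m/2}\chi(\cdot/R_1),\qquad \hat\psi^+=R_2^{-m/2}\chi(\cdot/R_2),\qquad
f_g(p)=\psi^-(p)\,\iota[\psi^+](gz_{\sqrt hp}).
$$
We have $g_+z_p=gz_{\sqrt hp}\,a_{T/2}$. The claim about $\bP_+$ follows from the
invariance of $dg$ and~\eqref{e:equiv}.

Next, $\hat f_g(q)=\iota[\psi_q](g)$, where
$\hat\psi_q(\zeta)=\hat\psi^+(\zeta)\hat\psi^-(\zeta+q)$. By Plancherel's theorem,
$$
\int\big\|\psi_q-\hat\psi^+(q)\,e^{-iq\,\cdot}\psi^-\big\|^2\,dq
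\leq\|\nabla\hat\psi^+\|^2\,\|\nabla\psi^-\|^2=o(1).
$$
We claim that for $|q|\leq R_2$,
$$
[e^{-iq\,\cdot}\psi^-]=\pi(\bar z_{\sqrt hq})[\psi^-]+O(hR_1^2R_2^2)\quad\text{in }L^2(N).
$$
Indeed, differentiate $\pi(\bar z_{-s\sqrt hq})[e^{-isq\,\cdot}\psi^-]$ in $s\in[0,1]$
using~\eqref{e:generators}. The terms containing $\lambda$ cancel. On these vectors
$w,r,\partial_w,\partial_r$ have sizes $\sqrt h$, $\sqrt hR_1$, $1/\sqrt h$ and
$R_2/\sqrt h$. So the largest remaining term has the form $\sqrt h\,q\,r^2\partial_r$, and
the claim follows.

Since $hR_1^2R_2^2=h^{0.06}$, we conclude that
$$
\hat f_g(q)=\hat\psi^+(q)\,\iota[\psi^-](g\bar z_{\sqrt hq})+o(1)\quad\text{in }L^2(dg\,dq).
$$
As $g_-\bar z_q=g\bar z_{\sqrt hq}\,a_{-T/2}$, the claim about $\bP_-$ follows as before.
\end{proof}

We also need a standard localization by band limited cutoffs, compare~\cite{BD}.

\begin{lemm}\label{l:local}
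If $RR'\geq1$, then
$$
\|\one_Y\cF\one_X\|\leq C\sup_{I,J}\|\one_{Y(1/R)\cap J}\,\cF\,\one_{X(1/R')\cap I}\|,
$$
where $I$ and $J$ run over cubes of side $R$ and $R'$ respectively.
\end{lemm}

\begin{proof}
Take a Schwartz function $\chi$ with $|\chi|\geq1$ on the unit cube and with $\hat\chi$
supported in the unit ball. Tile $\R^m$ by cubes $I$ of side $R$, and let $\chi_I$ be the
rescaled copies of $\chi$. If $\hat f$ is supported in $Y$, then $\widehat{\chi_If}$ is
supported in $Y(1/R)$. Moreover,
$$
\|\one_Xf\|^2\leq\sum_I\|\one_{X\cap I}\chi_If\|^2,\qquad
\sum_I\|\chi_If\|^2\leq C\|f\|^2 .
$$
Hence $\|\one_Y\cF\one_X\|\leq C\sup_I\|\one_{Y(1/R)}\cF\one_{X\cap I}\|$. Repeat the
argument with the two sets exchanged, and cover $I(1/R')$ by $3^m$ cubes of side $R$.
\end{proof}

\section{Proof of the main theorem}

Consider a sequence of normalized eigenfunctions with $h\to0$. We take limits along a fixed
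nonprincipal ultrafilter, so that every bounded sequence converges. Put
$$
\omega=\sup_{\mathcal K\subset\cX\ \text{compact}}\ \lim\mu(\mathcal K).
$$
We will show that
\begin{equation}\label{e:goal}
\omega\geq c_m>0,\qquad\text{where $c_m$ depends only on $m$.}
\end{equation}
This implies the theorem with $c_\XX=c_m/(2C_\XX)$. Indeed, if the theorem fails, there are
compact sets $\mathcal K_j$ exhausting $M$ and normalized eigenfunctions with
$\|u_j\|^2_{L^2(\mathcal K_j)}<c_\XX$. The eigenfunctions with eigenvalue below a given
bound span a finite dimensional space, so $h\to0$. Then Lemma~\ref{l:mass} gives
$\omega\leq c_m/2$, a contradiction.

From now on we may assume that $\omega\leq10^{-4}$.

\subsection{A priori bounds}
Let $I\subset[-0.4T,0.4T]$ be an interval of length at least $0.05T$. Denote by $\bP_I$ the
law of $ga_t$, where $g$ has law $\mu$ and $t$ is independent and uniform in $I$. Put
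$$
\bP=\bP_{[0.25T,\,0.35T]}.
$$

\begin{lemm}\label{l:apriori}
For each fixed $L$,
$$
\lim\bP_I(\sO_L)\leq\omega,\qquad
\lim\bP_I\big(\sB\cap\{H<T/200\}\big)\geq5\cdot10^{-4}.
$$
\end{lemm}

\begin{proof}
Let $s>L$. By~\eqref{e:stationary} we have $\lim\bP_I(H\leq s)\leq\omega$. A point of
$\sO_L$ with $H>s$ is within time $L$ of a top of height more than $s$. Such tops are at
least $2s$ apart in time. Hence $\lim\bP_I(\sO_L)\leq\omega+L/s$, and we let $s\to\infty$.

Next we bound the height. At height $s$, a fixed left invariant vector field on the
nilmanifold of a cusp has length $O(e^{-s/2})$. The function $\iota\gamma_{\sigma^0}$ has
mean zero on these nilmanifolds, and its first derivatives are $O(1/h)$ in $L^2$. The
Poincar\'e inequality gives $\mu(H\geq s)\leq Ce^{-s}h^{-2}$. Together
with~\eqref{e:stationary}, this shows that $\bP_I(H\geq3T)=o(1)$.

Apply~\eqref{e:stationary} to $\phi=\min(H/T,3)$ at the two ends of $I$. This gives
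$\int_{\{0<H<3T\}}H'\,d\bP_I=o(1)$. By (E1) we have $|H'|\geq0.9$ outside $\sO_4$.
Therefore $b_I=\lim\bP_I(\sB)$ satisfies $b_I\geq0.9(1-\omega-b_I)$, so $b_I\geq0.46$.

Finally, let $\psi$ be the continuous piecewise linear function which rises from $0$ to $1$
on $[0,\frac1{200}]$, then falls to $0$ with slope $-\frac13$, and vanishes elsewhere.
Apply~\eqref{e:stationary} in the same way to $\phi=\psi(H/T)\min(H',0)$. The derivative of
$\phi$ along the flow vanishes off $\sB$. On $\sB$ it is at most $T^{-1}\psi'(H/T)(H')^2$,
because $H$ is concave. Hence $\int_\sB\psi'(H/T)(H')^2\,d\bP_I\geq-o(1)$. If $y$ denotes
the second limit in the lemma, we obtain
$$
200y\geq\tfrac13\cdot0.81\,(0.46-\omega-y),
$$
which gives $y\geq5\cdot10^{-4}$.
\end{proof}

Let $W(\eps,\ell_0)$ be the set of $g\in\cX$ such that for some $\ell\in[\ell_0,0.6T]$,
$$
ga_t\in\sB\quad\text{for all }t\in(-\ell,-\eps\ell).
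$$
These sets decrease as $\ell_0$ grows. Put
$$
F(\eps)=\lim_{\ell_0\to\infty}\lim\bP\big(W(\eps,\ell_0)\big),\qquad b=\lim\bP(\sB).
$$

\begin{lemm}\label{l:F}
For $0<\eps\leq\frac1{10}$ we have $b-\omega+10^{-4}\eps\leq F(\eps)\leq b+8\eps$.
\end{lemm}

\begin{proof}
Write $W=W(\eps,\ell_0)$ and fix a trajectory $ga_t$.

For the upper bound, let $t\in[0.25T,0.35T]$ and $ga_t\in W\setminus\sB$. Then $t$ follows
the end of a descent by at most $\frac\eps{1-\eps}$ times the length of the part of that
descent in $[-0.35T,0.35T]$. Descents are disjoint, so such $t$ form a set of measure at
most $0.8\eps T$. Thus $\bP(W\setminus\sB)\leq8\eps$.

For the lower bound, consider the descents of length at least $\ell_0$ which end at a time
$e\in[0.25T,0.34T]$. Let $\ell_e$ be the minimum of the length and $T/100$, and put
$S=\bigcup_e[e,e+\eps\ell_e]$. Then $S\subset[0.25T,0.35T]$, and $ga_t\in W$ for $t\in S$.

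Let $S_0$ be a component of $S$. The intervals $(e-\ell_e,e)$ with $e\in S_0$ are disjoint
and lie in an interval of length $(1+1/\eps)|S_0|$. By (E2), the trajectory is outside
$\sB$ during at least half of $S_0$. So the time spent in $W\setminus\sB$ is at least
$\frac\eps3\sum_e\ell_e$.

By (E1), the sum $\sum_e\ell_e$ is at least the time spent in
$\sB_{\ell_0}\cap\{H<T/200\}$ during $[0.25T,0.33T]$. By Lemma~\ref{l:apriori}, the mean of
this time is at least $0.08T(4\cdot10^{-4}-o(1))$. Hence
$\lim\bP(W\setminus\sB)\geq10^{-4}\eps$. It remains to note that $\sB_{\ell_0}\subset W$
and $\lim\bP(\sB_{\ell_0})\geq b-\omega$.
\end{proof}

\subsection{The uncertainty principle}
Put $\eps_0=1/(200(m+2))$. Let $Z(\eps,L)$ be the set of $g\in\cX$ such that, for some
$j\in(0,0.6T]$, the trajectory spends time more than $\eps j/100$ in $\sO_L$ during
$[-j,0]$.

\begin{prop}\label{p:up}
For each $\eps\in(0,\eps_0]$ there are $L,C,c>0$ such that the following holds for all
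large $\ell_0$. Let $g\in\cX$ and $\ell_0\leq\ell\leq0.6T$. Put $k=\eps\ell$,
$\tilde\ell=\min(\ell,0.45T)$, and
\begin{align*}
X&=\big\{|p|\leq R_1:\ g_+z_p\notin W(0.92\eps,\ell_0/2)\cup Z(\eps,L)\big\},\\
Y&=\big\{|q|\leq R_2:\ g_-\bar z_qa_t\in\sB\ \text{ for all }t\in[-\tilde\ell,-k]\big\}.
\end{align*}
Then $\|\one_Y\cF\one_X\|\leq Ce^{-c\ell}$.
\end{prop}

\begin{proof}
Choose $L\geq1+400/\eps$ so large that Lemma~\ref{l:ascent} applies to $L-1$. Note that
$\tilde\ell\geq0.75\ell$ and $k\leq\ell/600$. By (E4), if $e^k\leq R\leq e^{\tilde\ell}$
and $J$ is a cube of side $R'$, then
\begin{equation}\label{e:Y}
|Y(1/R)\cap J|\leq C(1+R'e^k)^mR^{-m}.
\end{equation}
Below, the trajectory of $p$ means $t\mapsto g_+z_pa_t$.

\smallskip
\emph{1. Early ascents.}
Let $X_1$ consist of the $p\in X$ whose trajectory spends time at least $k/100$ in $\sA_L$
during $[-\tilde\ell,-k]$. Take $R=e^{\tilde\ell}$ and $R'=C_Le^{-k}$, where $C_L$ is a
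large constant. By (E3), the points of $X_1(1/R')$ have the same property with $\sA_{L-1}$.
Lemma~\ref{l:ascent}, started at time $-\tilde\ell$, shows that for each cube $I$ of side
$R$,
$$
|X_1(1/R')\cap I|\leq CR^me^{-k/200+\ell/(L-1)}\leq CR^me^{-k/400}.
$$
Now Lemma~\ref{l:local}, \eqref{e:Y} and the Hilbert--Schmidt bound give
$\|\one_Y\cF\one_{X_1}\|^2\leq Ce^{-k/400}$.

\smallskip
\emph{2. The remaining trajectories.}
Let $p\in X_2=X\setminus X_1$ and put $k'=1.05k$. Since $g_+z_p\notin Z(\eps,L)$, the
trajectory spends time at most $k/100$ in $\sO_L$ during $[-\tilde\ell,0]$. So it spends
time at most $k/50$ outside $\sB$ during $[-\tilde\ell,-k]$. In particular it is descending
at some time in $[-\tilde\ell,-\tilde\ell+k]$. Let $t^*$ and $e$ be the beginning and the
end of this descent. By (E2),
\begin{equation}\label{e:descent}
t^*\leq-\tilde\ell+k,\qquad e\geq-1.04k .
\end{equation}
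Since $g_+z_p\notin W(0.92\eps,\ell_0/2)$, we have
$e\leq-0.92\eps(\tilde\ell-k)\leq-0.6k$. Using (E2) again, we find that
\begin{equation}\label{e:late}
\text{the trajectory spends time at least $k/4$ in $\sA_L$ during $[-k',0]$.}
\end{equation}
If $\ell\leq0.45T$, then also
\begin{equation}\label{e:notlong}
t^*\geq-1.15\tilde\ell .
\end{equation}
Indeed, $1.04\leq0.92\cdot1.15$, so otherwise $g_+z_p$ would lie in
$W(0.92\eps,\ell_0/2)$.

\smallskip
\emph{3. A very long excursion.}
Suppose that~\eqref{e:notlong} fails for some $p\in X_2$. Then $\tilde\ell=0.45T$ and
$t^*<-0.5175T$. By symmetry, the excursion contains $[-1.035T+2k,-2k]$. By (E1), the point
$g_+z_pa_{-T}=g_-z_{hp}$ has height at least $0.035T-2k-2$.

Fix a lift of $g$ to $G$. For $|q|\leq R_2$, the point $g_-\bar z_qa_{-k}o$ is within
distance $2\log R_2+k+C=0.02T+k+C$ of $g_-z_{hp}o$. Since $k\leq0.001T$, all these points
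lie in one horoball. By (E4), $\operatorname{diam}Y\leq Ce^{-\tilde\ell}$.

We argue as in Step 1 with $R=e^{\tilde\ell}$ and $R'=C_L$, using~\eqref{e:late}. This
gives $|X_2(1/R')\cap I|\leq CR^me^{-k/10}$ and $|Y(1/R)|\leq CR^{-m}$. Hence
$\|\one_Y\cF\one_{X_2}\|^2\leq Ce^{-k/10}$, which finishes the proof in this case.

\smallskip
\emph{4. Comparable excursions.}
Suppose now that~\eqref{e:notlong} holds for all $p\in X_2$. Let $\mathcal E\subset\cX$ be
the set of points which spend time at least $k/4$ in $\sA_L$ during $[0,k']$. Let
$\mathcal E'$ be the same set with $\sA_{L-1}$ in place of $\sA_L$. By (E3), $\mathcal E'$
contains a neighbourhood of $\mathcal E$ of radius comparable to $e^{-k'}$. By mollifying,
we obtain $\Psi:\cX\to[0,1]$ which is supported in $\mathcal E'$, equals $1$ on a smaller
neighbourhood of this kind, and satisfies $\|\Psi\|_{C^{m+3}}\leq Ce^{(m+3)k'}$.

We apply Lemma~\ref{l:local} with $R=e^{k'+0.98\tilde\ell}\leq e^{\tilde\ell}$ and
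$R'=C_L$. Let the cube $I$ meet $X_2(1/R')$, and choose $p_1\in X_2$ within distance $1$
of $I$. Take $\chi\in C_c^\infty(\R^m;[0,1])$ equal to $1$ on a sufficiently large fixed
ball, and put
$$
\Phi(p)=\chi\big((p-p_1)/R\big)\,\Psi(g_+z_pa_{-k'}).
$$
By~\eqref{e:late}, we have $\Phi=1$ on $X_2(1/R')\cap I$. Lemma~\ref{l:ascent}, started at
time $-k'$, gives
\begin{equation}\label{e:near}
\|\hat\Phi\|_\infty\leq\|\Phi\|_{L^1}\leq CR^me^{-k/10}.
\end{equation}

The point $g_+z_{p_1}a_{-k'}$ lies in $\sB$. By~\eqref{e:descent} and~\eqref{e:notlong},
its top is at a time $-\log\varrho$ with
$e^{0.99\tilde\ell}\leq\varrho\leq e^{1.15\tilde\ell}$. Therefore
$\varrho^{0.85}\leq e^{-k'}R\leq\varrho^{0.99}$. Lemma~\ref{l:chirp}, applied in the
variable $r=e^{-k'}(p-p_1)$, gives
\begin{equation}\label{e:far}
|\hat\Phi(q)|\leq CR^m\varrho^{-1/20}e^{(m+3)k'}\qquad\text{for }|q|\geq e^{-k}.
\end{equation}

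Put $Y'=Y(1/R)\cap J$. By Schur's test,
$$
\|\one_{Y'}\cF\one_{X_2(1/R')\cap I}\|^2\leq\|\one_{Y'}\cF\Phi\cF^{-1}\one_{Y'}\|
\leq\sup_q\int_{Y'}|\hat\Phi(q-q')|\,dq'.
$$
We split the integral at $|q-q'|=e^{-k}$ and use~\eqref{e:Y}, \eqref{e:near}
and~\eqref{e:far}. The result is at most
$$
Ce^{-k/10}+C\varrho^{-1/20}e^{mk+(m+3)k'}\leq Ce^{-k/10}+Ce^{-\ell/50},
$$
by the choice of $\eps_0$. This completes the proof.
\end{proof}

\subsection{End of the proof}
Let $0<\eps\leq\eps_0/2$, put $\eps'=1.01\eps$, and take $L$ from Proposition~\ref{p:up}
for $\eps'$. Let $\mathcal Y$ be the set of $g\in\cX$ such that, for some \emph{integer}
$\ell\in[\ell_0,0.6T]$, the trajectory stays in $\sB$ during
$[-\min(\ell,0.45T),-\eps'\ell]$.

Orthogonal projections $\Pi_1,\Pi_2$ satisfy $\Pi_1+\Pi_2\leq1+\|\Pi_1\Pi_2\|$. We sum the
bound of Proposition~\ref{p:up} over $\ell$, apply this inequality to the function $f_g$ of
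Lemma~\ref{l:model}, and integrate over $g$. This gives
\begin{equation}\label{e:compare}
\bP_-(\mathcal Y)\leq\bP_+\big(W(0.92\eps',\ell_0/2)\big)+\bP_+\big(Z(\eps',L)\big)
+Ce^{-c\ell_0}.
\end{equation}

Next we replace $\bP_\pm$ by $\bP$. For $E\subset\cX$ and $s>0$, define
$$
\phi(g)=\max\Big(0,\ 1-\delta^{-1}\inf_{g'\in E}\ \sup_{-sT-L\leq t\leq L}
\operatorname{dist}(ga_t,g'a_t)\Big).
$$
The derivatives of $\phi$ along $\fv\oplus\fz$, $\bar\fv$ and $\bar\fz$ are $O(1)$,
$O(h^{-s/2})$ and $O(h^{-s})$ respectively. Comparing with~\eqref{e:resolve}, we see that
for small $h$ the function $\phi$ is resolved
\begin{itemize}
\item by $\sigma^-=(h^{0.75},h^{0.54})$ if $s=0.45$;
\item by $\sigma^+=(h^{0.25},h^{0.01})$ if $s=0.6$;
\item by $(e^{t/2}\sqrt h,e^t\sqrt h)$ for all $t\in[0.25T,0.35T]$, in both cases.
\end{itemize}
By Lemmas~\ref{l:packet} and~\ref{l:model} and by~\eqref{e:equiv}, the integral
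$\int\phi\,d\bP$ equals $\int\phi\,d\bP_-+o(1)$ in the first case, and
$\int\phi\,d\bP_++o(1)$ in the second. We have $\phi=1$ on $E$, and (E3) controls the set
where $\phi>0$. For large $\ell_0$ we obtain
\begin{align*}
\bP\big(W(\eps,\ell_0+2)\big)&\leq\bP_-(\mathcal Y)+o(1),\\
\bP_+\big(W(0.92\eps',\ell_0/2)\big)&\leq\bP\big(W(0.95\eps,\ell_0/2-1)\big)+o(1),\\
\bP_+\big(Z(\eps',L)\big)&\leq\bP\big(Z(\eps',L+1)\big)+o(1).
\end{align*}
The Hardy--Littlewood maximal inequality, applied on each trajectory, and
Lemma~\ref{l:apriori} give
$$
\lim\bP\big(Z(\eps',L+1)\big)
\leq\frac{200}{\eps}\cdot7\,\lim\bP_{[-0.35T,\,0.35T]}(\sO_{L+1})
\leq\frac{1400\,\omega}{\eps}.
$$
We substitute these bounds into~\eqref{e:compare}, take the limit in $h$, and then let
$\ell_0\to\infty$. All constants depending on $\Gamma$ disappear, and we are left with
$$
F(\eps)\leq F(0.95\eps)+1400\,\omega/\eps\qquad\text{for }0<\eps\leq\eps_0/2 .
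$$

Iterate this inequality, starting from $\eps_1=\eps_0/2$, until the argument of $F$ first
drops below $10^{-6}\eps_1$. The errors add up to at most $3\cdot10^{10}\omega/\eps_1$.
Lemma~\ref{l:F} then gives
$$
b-\omega+10^{-4}\eps_1\leq b+8\cdot10^{-6}\eps_1+3\cdot10^{10}\omega/\eps_1 .
$$
Hence $\omega\geq10^{-15}\eps_1^2$. This proves~\eqref{e:goal} and the theorem.

\section*{Appendix}
\refstepcounter{section}
\renewcommand{\thesection}{A}

It remains to prove the two lemmas on wave packets.

\begin{proof}[Proof of Lemma~\ref{l:packet}]
Let $\sigma$ resolve $\phi$ and put $\tau=h^{1/200}$. For $Y$ in $\fv,\fz,\bar\fv,\bar\fz$,
let $s_Y$ be $\sigma_1,\sigma_2,h/\sigma_1,h/\sigma_2$ respectively. For $Y$ in a
coordinate basis of these spaces,
$$
s_Y\,d\pi(Y)\varphi_\sigma=(L_Y\varphi)_\sigma+O(\beta+h/\beta)\quad\text{in }L^2(N),
$$
where $L_Y$ runs over the operators $-\partial_{x_j}$ and $-ix_j$ on $\R^d$. Indeed, for
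$Y\in\fv$ the extra terms $w\,\partial_r$ contribute $O(\beta)$. By homogeneity, each
monomial of the fields $V_Y$ in~\eqref{e:generators} contributes $O(h\beta^n)$ with
$n\geq-1$. Here and below, the implied constants are bounded by fixed Schwartz seminorms of
the functions involved.

Consider the sesquilinear form
$$
Q(\varphi,\psi)=\int_\cX\phi\cdot\iota\varphi_\sigma\cdot\overline{\iota\psi_\sigma}\,dg .
$$
Integrating by parts along $Y$ and using~\eqref{e:resolve}, we get
$Q(L_Y\varphi,\psi)+Q(\varphi,L_Y\psi)=O(\tau)$. Therefore
$$
Q(P\varphi,\psi)=Q(\varphi,P^*\psi)+O(\tau)
$$
whenever $P$ is a creation operator, an annihilation operator, or a product of two of them.

Let $e_\alpha$ be the Hermite basis, with $e_0=\gamma$. Taking for $P$ the number
operators shows that $Q(e_\alpha,e_{\alpha'})=O(\tau)$ for $\alpha\neq\alpha'$. Taking the
creation operators shows that $Q(e_\alpha,e_\alpha)=Q(e_0,e_0)+O(\tau)$. The constants grow
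at most polynomially in $\alpha$ and $\alpha'$. Consequently
\begin{equation}\label{e:scalar}
\int\phi\,d\mu_{\varphi_\sigma}=\int\phi\,d\mu_{\gamma_\sigma}+O(\tau),
\end{equation}
uniformly for unit vectors $\varphi$ in a bounded subset of $\mathcal S(\R^d)$.

In particular, $\int\phi\,d\mu_{\gamma_\sigma}$ changes by $O(\tau)$ when $\sigma_1$ and
$\sigma_2$ are multiplied by factors in $[\frac12,2]$. The left side of~\eqref{e:resolve}
is convex in $(\log\sigma_1,\log\sigma_2)$. So we can pass from $\sigma$ to $\tilde\sigma$
in $O(T)$ such steps, through parameters which all resolve $\phi$. Since $T\tau=o(1)$, the
lemma follows from~\eqref{e:scalar}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:mass}]
We have $\pi(g)v_K(x)=c_0P(go,x)^{\rho+i\lambda}$, where $P(y,x)$ is the Poisson kernel and
$|c_0|$ depends only on $\XX$. The gradient $\nabla_y\log P(y,x)$ is the unit vector
pointing from $y$ to $x$. Fix a radial $\chi\in C_c^\infty(T_o\XX)$ with $\int\chi\neq0$,
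and define
$$
E(y)=h^{-\frac{d+1}4}\chi\Big(\frac{\exp_o^{-1}y}{\sqrt h}\Big)P(y,0)^{-i\lambda},\qquad
v(x)=c_0h^{-\frac{2d+1}4}\int_\XX E(y)P(y,x)^{\rho+i\lambda}\,dy .
$$

Let $\vartheta(x)$ be the angle between $x$ and $0$, seen from $o$. Near $o$, the phase
$\log P(y,x)-\log P(y,0)$ has gradient comparable to $\vartheta(x)$, and its higher
derivatives in $y$ are $O(\vartheta(x))$. Integration by parts gives, for every $n$,
$$
|v(x)|\leq C_nh^{-d/4}\big(1+\vartheta(x)/\sqrt h\big)^{-n}|v_K(x)| .
$$
The function $P(o,\cdot)$ has a critical point at $0$. Expanding the phase to second order
at $(o,0)$, we find that $h^{d/4}v(\sqrt hx)$ converges pointwise to a nonzero multiple
$\varphi(x)$ of $e^{iq(x)}\hat\chi(\mathcal Lx)$. Here $q$ is a real quadratic form and
$\mathcal L$ is an injective linear map, so $\varphi$ is a Schwartz function. Together with
the last bound, this shows that $\|v-\varphi_{\sigma^0}\|_{L^2}=o(1)$.

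Choose a compactly supported Lipschitz $\phi$ with $\one_{\mathcal K}\leq\phi\leq1$. By
Lemma~\ref{l:packet},
$$
\mu(\mathcal K)\leq\|\varphi\|^{-2}\int\phi\,|\iota v|^2\,dg+o(1),\qquad
\iota v(g)=h^{-\frac{2d+1}4}\int_\XX E(g^{-1}y)\,u(y)\,dy .
$$
The functions $E_g=E(g^{-1}\cdot)$ are coherent states, parametrized by the unit tangent
bundle $G/M_0$, which has dimension $2d+1$. For small $h$ and
$g\in\operatorname{supp}\phi$, their supports embed in a fixed compact set
$\mathcal K'\subset M$. By the size of the supports and integration by parts,
$$
|\langle E_g,E_{g'}\rangle|\leq C_n\big(1+\operatorname{dist}(gM_0,g'M_0)/\sqrt h\big)^{-n},
$$
with constants depending only on $\XX$ and $n$. Schur's test now gives
$\int\phi\,|\iota v|^2\,dg\leq C\|u\|^2_{L^2(\mathcal K')}$, where $C$ depends only
on~$\XX$.
\end{proof}

\end{document}
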